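\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[a4paper,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\esslim}{ess\,lim}
\DeclareMathOperator*{\esssup}{ess\,sup}

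\begin{document}
\title{Nonlinear gradient noise removes shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in any dimension, genuinely nonlinear conservative gradient noise makes every bounded kinetic solution of a degenerate diffusion equation almost surely continuous at each fixed positive time. The diffusion may vanish identically. For scalar conservation laws with non-degenerate, spatially inhomogeneous Brownian flux we obtain H\"older continuity of every order below one, which is optimal up to the endpoint.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the regularity of bounded solutions of
\begin{equation}\label{eq:main}
du=\big(\Delta\Phi(u)+\nabla\cdot G(x,u)\big)\,dt+\sum_{k=1}^n\nabla\cdot\sigma^k(x,u)\circ d\beta^k_t\qquad\text{on }(0,T)\times\T^d .
\end{equation}
Here $\beta$ is an $n$-dimensional Brownian motion and $\Phi$ is non-decreasing; it may be constant on intervals, or zero. We show that if the noise is genuinely nonlinear, then at each fixed time $t>0$, almost surely, no solution has a discontinuity (Theorem \ref{thm:cont} below). If $\Phi=0$ and the vectors $\D_u^2\sigma^k$ span $\R^d$, then $u(t)\in C^\lambda(\T^d)$ for every $\lambda<1$ (Theorem \ref{thm:holder} below).

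Equations of this form describe particle systems with common noise and appear in fluctuating hydrodynamics. Dareiotis and Gess \cite{DG20} proved that \eqref{eq:main} is well posed in the class of entropy solutions when $\Phi$ is of porous medium type. The pathwise theory, which includes $\Phi=0$, is due to Lions, Perthame and Souganidis \cite{LPS13,LPS14}, Gess and Souganidis \cite{GS15,GS17b}, and Fehrman and Gess \cite{FG19}. Without noise and diffusion, shocks form and persist, and a constant linear transport noise only translates them (see the discussion in \cite{FGP10}). It is natural to ask how much regularity a nonlinear noise restores.

Two kinds of answers are known. Stochastic averaging lemmas \cite{LPS12,GS17a,GS17b,CG19} give fractional Sobolev regularity for spatially homogeneous fluxes. For the Burgers flux they give $W^\lambda_1$ with $\lambda<1/2$, against $\lambda<1/3$ from deterministic averaging \cite{LPT94}. Such estimates do not exclude jumps. On the other hand, for $d=n=1$ and a homogeneous, uniformly convex flux, the solution is Lipschitz whenever $\beta$ is not at a running extremum. This follows from the work of Gassiat and Gess \cite{GG19}, Hoel, Karlsen, Risebro and Storr\o sten \cite{HKRS18}, and Lions and Souganidis \cite{LS20}. These results rest on the Hamilton--Jacobi formulation or on Ole\u\i nik's inequality, and neither is available for general multidimensional fluxes (cf.\ \cite{Hof83}). As far as we know, continuity caused by the noise had not been established for \eqref{eq:main} with $d\ge2$.

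The aim of the present work is to reach the exponent one in all dimensions, with fluxes depending on $x$. The model case is $du=u\nabla u\circ d\beta$. Galilean invariance and comparison give
\begin{equation}\label{eq:galilei}
u(t,x)\le u\big(t,x+c(\beta_t-\beta_s)\big)+c\qquad(c>0,\ s<t).
\end{equation}
This is a Lipschitz bound when $\beta_t$ is interior to the convex hull of the earlier path. A general flux has no such symmetry, and we proceed in two stages.

First, at suitable small scales before a given time, the Brownian path runs quickly and many times along one closed curve. The corresponding blow-up limit is an ancient solution driven by a periodic path, and we show that it is reversible, hence continuous. A De Giorgi iteration transfers the continuity to $u$. Second, once the jumps are small, a version of \eqref{eq:galilei} holds up to an error controlled by the entropy dissipation. The dissipation is in turn controlled by the squared distance of $u$ from a set of Lipschitz functions. Together these two facts make the distance decay faster than geometrically from scale to scale.

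Several tools come from earlier work. Blow-up arguments for conservation laws go back at least to De Lellis, Otto and Westdickenberg \cite{DOW03}, and De Giorgi's method was brought to them by Silvestre \cite{Sil19}. Our averaging lemma adapts to variable coefficients the approach of \cite{BD99,GS17a,CG19}, with the notion of irregular path of Catellier and Gubinelli \cite{CG16}. We also use relative entropy \cite{Daf79}, the kinetic form of Kruzhkov's doubling of variables \cite{Per98}, and a variant of Lipschitz truncation \cite{AF84}.

The results are stated in Section 2. Section 3 contains the properties of the Brownian path and the averaging lemma. Continuity is proved in Section 4. Section 5 gives the estimates on the distance to Lipschitz functions, which are iterated in Section 6. The appendix shows that bounded entropy solutions in the sense of \cite{DG20} are covered.

\subsection{Notation}
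Objects on $\T^d$ are identified with their periodic extensions. Points of $\R^d\times\R$ are written $p=(x,v)$, and $\Delta$ acts on $x$ only. For a path $z$ we put $z_{s,t}=z_t-z_s$, and for $e\in\R^d$ we put $\delta_ef=f(\cdot+e)-f$, the shift being in $x$. The kinetic function of $u$ is $\chi_t(x,v)=I_{v<u(t,x)}$. Lebesgue measure is denoted by $|\cdot|$, and $B_r$ is the ball of radius $r$ about the origin. For a measure $q$ in $(t,x,v)$ and a time interval $I$, we write $q(I)$ for the mass of $\{t\in I\}$. The letter $N$ denotes constants, and $A\lesssim B$ means $A\le NB$. A repeated index $k$ is summed from $1$ to $n$.

\section{Formulation and main results}

Fix $K\ge1$ and $\theta\in(0,1]$, and set
\[
J=(-K-1,K+1),\qquad \alpha=\tfrac12-\tfrac{\theta}{256},\qquad\gamma=\tfrac{\theta^2}{200}.
\]
Let $a(x,v)$ be the $d\times n$ matrix with columns $-\D_v\sigma^k(x,v)$.

\begin{assumption}\label{as:1}
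The function $\Phi\in C^1(\R)$ is non-decreasing and $\Phi'\in C^\theta_{loc}$. The functions $G,\sigma^k:\T^d\times\R\to\R^d$ are smooth, with bounded derivatives of all positive orders. For some $N_0$, all $(x,v)\in\T^d\times J$, all unit vectors $\xi\in\R^d$ and all $\eps>0$,
\begin{equation}\label{eq:nonlin}
\big|\{v'\in J:\ |(a(x,v')-a(x,v))^{\top}\xi|\le\eps\}\big|\le N_0\eps^\theta .
\end{equation}
\end{assumption}

\begin{assumption}\label{as:2}
We have $\Phi=0$, and $\D_va$ has rank $d$ at every point of $\T^d\times\bar J$.
\end{assumption}

\begin{remark}
Condition \eqref{eq:nonlin} is the $x$-dependent form of the genuine nonlinearity condition of \cite{GS17a}. The rank condition implies it with $\theta=1$. Both hold for $\sigma^k(x,v)=f^k(x)s(v)$ if the vectors $f^k(x)$ span $\R^d$ for each $x$ and $s''\ne0$ on $\bar J$. They also hold for the noise $\sum_i\D_{x_i}A^i(u)\circ d\beta^i$ if $(A^i)''\neq0$ on $\bar J$. Zeros of finite order of $s''$ or $(A^i)''$ are allowed in \eqref{eq:nonlin}. Since the solutions will be bounded by $K$, the global bounds in Assumption \ref{as:1} can be arranged by a cut-off.
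\end{remark}

Put $\sigma^0=G$ and $\sV_k=(-\D_v\sigma^k,\nabla_x\cdot\sigma^k)$ for $0\le k\le n$. These vector fields on $\R^{d+1}$ are divergence free. Hence the flow $\varphi_t$ of $dp=\sV_0(p)\,dt+\sV_k(p)\circ d\beta^k$ consists of smooth, volume preserving diffeomorphisms. Let $\varphi_{s,t}=\varphi_t\circ\varphi_s^{-1}$. The Euler estimate for rough differential equations, applied to the flow and its derivatives \cite[Chapters 10, 11, 17]{FV10}, gives almost surely
\begin{equation}\label{eq:euler}
\|\varphi_{s,t}-\id-\sV_k\beta^k_{s,t}\|_{C^2_b(\R^{d+1})}\le N(\omega)|t-s|^{2\alpha}\qquad\text{for all }s,t\in[0,T].
\end{equation}

Since we shall rescale the equation, we state the definition for a general flow.

\begin{definition}\label{def:sol}
Let $(\varphi_t)_{t\in I}$ be smooth, volume preserving diffeomorphisms of $\R^{d+1}$, continuous in $t$ with values in $C^2_{loc}$, and let $b\in C(\R)$. Let $u$ be measurable on $I\times\R^d$ and let $q\ge0$ be a locally finite measure on $I\times\R^{d+1}$. The pair $(u,q)$ \emph{solves $\Pi(\varphi,b)$} if, for all $s<t$ outside a null set and all $\psi\in C^\infty_c(\R\times\R^{d+1})$, the function $\phi_r=\psi_r\circ\varphi_r^{-1}$ satisfies
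\begin{equation}\label{eq:kin}
\int\chi_t\phi_t-\int\chi_s\phi_s=\int_s^t\!\!\int\chi_r\big((\D_r\psi_r)\circ\varphi_r^{-1}+b(v)\Delta\phi_r\big)\,dp\,dr-\int_{(s,t]\times\R^{d+1}}\D_v\phi\,dq .
\end{equation}
For fixed $\omega$, a \emph{kinetic solution} of \eqref{eq:main} is a function $u:(0,T)\times\T^d\to[-K,K]$ such that $(u,q)$ solves $\Pi(\varphi(\omega),\Phi')$ for some finite measure $q$ on $(0,T)\times\T^d\times[-K,K]$.
\end{definition}

We call a function of the form $\psi\circ\varphi_t^{-1}$, with $\psi$ independent of time, \emph{transported}. Times at which \eqref{eq:kin} is used are always taken outside the null set.

\begin{remark}\label{rem:sol}
Testing with transported functions is the pathwise formulation of \cite{LPS13,GS15,GS17b,FG19}. Entropy solutions in the sense of \cite{DG20} which are bounded by $K$ are kinetic solutions, see Proposition \ref{prop:app}. No initial condition, adaptedness or uniqueness is required.

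Since $\chi=0$ and $q=0$ for $v>K$, the support of a test function need not be bounded above in $v$. Also, $\chi\equiv1$ satisfies \eqref{eq:kin} with $q=0$. Thus $-u$ solves a problem of the same kind, and each estimate for $\chi$ has a counterpart for $1-\chi$.
\end{remark}

\begin{theorem}\label{thm:cont}
Let Assumption \ref{as:1} hold. There is a random set $\cT\subset(0,T]$, almost surely of full measure and with $\bP(t\in\cT)=1$ for every $t\in(0,T]$, such that almost surely the following holds. For every kinetic solution $u$ and every $t_0\in\cT$ there is a function $u(t_0-)\in C(\T^d)$ with
\[
\esslim_{t\uparrow t_0}\|u(t)-u(t_0-)\|_{L_\infty(\T^d)}=0 .
\]
\end{theorem}

We have $u(t_0-)=u(t_0)$ for almost all $t_0$, and for all $t_0\in\cT$ if $u\in C([0,T];L_1(\T^d))$.

\begin{theorem}\label{thm:holder}
Let Assumptions \ref{as:1} and \ref{as:2} hold. Almost surely, for every kinetic solution $u$ and every $t_0\in\cT$,
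\[
u(t_0-)\in C^\lambda(\T^d)\quad\text{for all }\lambda<1,
\]
and $q((t_0-r,t_0))=O(r^M)$ as $r\downarrow0$, for all $M$. In particular, the entropy dissipation is carried by a Lebesgue null set of times.
\end{theorem}

For homogeneous fluxes we obtain, at all times, the analogue for $\theta=1$ of the regularity conjectured for deterministic conservation laws in \cite{LPT94}.

\begin{corollary}\label{cor}
Let Assumptions \ref{as:1} and \ref{as:2} hold, with $\sigma$ and $G$ independent of $x$. Let $u$ be the pathwise entropy solution of \cite{LPS13,GS17a} with $|u(0)|\le K$. Then almost surely $\sup_{t\in[s,T]}\|u(t)\|_{W^\lambda_1(\T^d)}<\infty$ for all $s>0$ and $\lambda<1$.
\end{corollary}

\begin{remark}
Consider $du=uu_x\circ d\beta$ on $\T$. Shocks do occur at exceptional times \cite{GG19,HKRS18}, so $\cT$ cannot be replaced by $(0,T]$. If $u_0$ is Lipschitz but not $C^1$, then with positive probability $u(t,x-u_0(x)\beta_t)=u_0(x)$ and $u(t)\notin C^1$. So the exponent in Theorem \ref{thm:holder} cannot exceed one. We do not know whether $u(t_0-)$ is Lipschitz for general fluxes, and we claim no H\"older exponent when $\Phi\neq0$.
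\end{remark}

\section{Auxiliary results}

For a path $z:I\to\R^n$, let $[z]_{\alpha,I}$ be the least $\Lambda\ge1$ such that for all $s<t$ in $I$ and $\xi\ne0$,
\begin{equation}\label{eq:irr}
|z_{s,t}|\le\Lambda|t-s|^\alpha,\qquad\Big|\int_s^te^{i\xi\cdot z_r}dr\Big|\le\Lambda|t-s|^\alpha|\xi|^{-2\alpha}.
\end{equation}
We only use $|I|\le1$, so the second bound is trivial for $|\xi|\le1$. Given $t_0$, set
\[
z^{\tau,\rho}_t=(\beta_{t_0+\tau t}-\beta_{t_0})/\rho\qquad(t\le0).
\]
Let $\mathsf e_1,\dots,\mathsf e_n$ be the standard basis of $\R^n$. Fix a continuous $\zeta^*:[-1,0]\to\bar B_1$ which vanishes on $[-\frac12,0]$ and takes each of the $2n$ values $\pm\mathsf e_k$ on some subinterval of $[-\frac34,-\frac12]$.

\begin{lemma}\label{lem:path}
There are constants $\Lambda_0$ and $(\Lambda_\delta)_{\delta>0}$, and a continuous $2$-periodic path $\zeta$ in $\R^n$, with the following properties. The point $\zeta_0=0$ is interior to the convex hull of the range of $\zeta$. For each $t_0\in(0,T]$, almost surely:
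\begin{enumerate}[(i)]
\item There are $\rho_j\to0$ such that, with $\tau_j=\rho_j^2/j^2$, the paths $z^j=z^{\tau_j,\rho_j}$ satisfy
\[
\sup_{[-j,0]}|z^j-\zeta|\le1/j,\qquad[z^j]_{\alpha,[-m-1,-m]}\le\Lambda_0\quad(m=0,\dots,j-1).
\]
\item Call $\rho$ \emph{$\delta$-good} if $z=z^{\rho^2,\rho}$ satisfies $\sup_{[-1,0]}|z-\zeta^*|\le\delta$ and $[z]_{\alpha,[-1,0]}\le\Lambda_\delta$. For each $\delta>0$, the set of $i\in\mathbb N$ such that $2^{-i}$ is $\delta$-good has positive lower density.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $[z]_{\alpha,I}$ is unchanged by reversing time or adding constants, so we may work on $[0,1]$. Let $B$ be a standard Brownian motion, $\eps\in(0,1]$ and $\alpha'\in(\alpha,\frac12)$.

\emph{Step 1.} We show that $[g+\eps B]_{\alpha'}$ is tight when the deterministic path $g$ ranges over a bounded subset of $C^{\alpha'}$. Let $Y=\int_s^te^{i\xi\cdot(g_r+\eps B_r)}dr$. The martingale $\mathbb E(Y|\mathcal F_r)$, $r\in[s,t]$, starts from a value of modulus at most $\min(t-s,2(\eps|\xi|)^{-2})$. Its It\^o integrand is bounded by $\eps|\xi|\int_0^\infty e^{-\eps^2|\xi|^2r/2}dr=2/(\eps|\xi|)$. Hence $\|Y\|_{L_\nu(\Omega)}\le N_{\nu,\eps}|t-s|^{1/2}|\xi|^{-1}$ for all $\nu<\infty$.

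The second bound in \eqref{eq:irr} is trivial if $t-s\le|\xi|^{-2}$. Moreover, $Y$ is Lipschitz in $(s,t,\xi)$ with constant $1+\sup|g+\eps B|$. For $|\xi|\in[2^i,2^{i+1}]$ it therefore suffices to check the bound on a grid of mesh $4^{-i}$, which has at most $N2^{(3n+4)i}$ points. At each point the bound with exponent $\alpha'$ fails with probability at most $N\Lambda^{-\nu}2^{-i\nu(1-2\alpha')}$. We take $\nu$ large and sum.

\emph{Step 2.} For $\Lambda_0$ large we can pick a path $\zeta$ in the support, for the uniform topology, of the law of $B$ restricted to $\{[B]_\alpha\le\Lambda_0-1\}$, with $0$ interior to the convex hull of its range. We claim that for all $\eps\in(0,1]$ and $\delta>0$,
\begin{equation}\label{eq:pos}
\bP\big(\sup|\eps B-\zeta|<\delta,\ [\eps B]_\alpha\le\Lambda_0\big)>0 .
\end{equation}
Write a standard Brownian motion as $\sqrt{1-\eps^2}B'+\eps B$, with $B'$ an independent copy of $B$. By Fubini's theorem there is $g\in C^{\alpha'}$ with $g_0=0$ such that, with positive probability, $\sup|g+\eps B-\zeta|<\delta/2$ and $[g+\eps B]_\alpha\le\Lambda_0-1$. Let $g^l$ be the dyadic piecewise linear interpolations of $g$. They are bounded in $C^{\alpha'}$ and converge uniformly.

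By Step 1 there is $\Lambda'$ such that, for every $l$, the preceding event meets $\{[g^l+\eps B]_{\alpha'}\le\Lambda'\}$ with positive probability. On the intersection, $[g^l+\eps B]_\alpha\le\Lambda_0$ if $l$ is large. Indeed, for small $t-s$ or large $|\xi|$ this follows from the bound with exponent $\alpha'$, and in the remaining range from the smallness of $g^l-g$. The Cameron--Martin theorem now gives \eqref{eq:pos}.

\emph{Step 3.} Extend $\zeta$ to an even $2$-periodic path. For fixed $j$, the conditions in (i) have positive probability, by \eqref{eq:pos} with $\eps=1/j$, time reversal, and independence of increments. The conditions in (ii) have positive probability if $\Lambda_\delta$ is large. The scaling $B\mapsto2B(\cdot/4)$ preserves Wiener measure and is ergodic. By Birkhoff's theorem, each of these events occurs at a positive proportion of the dyadic scales. It suffices to use countably many $\delta$, so both claims follow.
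\end{proof}

We let $\cT$ be the set of $t_0$ at which (i) and (ii) hold. It is jointly measurable in $(\omega,t_0)$, so it has full measure almost surely. From now on $\omega$ is fixed, \eqref{eq:euler} holds, and all arguments are pathwise.

\begin{lemma}\label{lem:av}
Let $R,\Lambda\ge1$ and $h\in(0,\frac12]$. Let $J'\subset(-R,R)$ be an interval, $D=(-R,R)^d\times J'$, and $I=(t_1,t_2)$ with $|I|\le1$. Let $(u,q)$ solve $\Pi(\varphi,b)$ on $I$, write $\varphi_{s,t}=(X_{s,t},V_{s,t})$, and assume:
\begin{enumerate}[(a)]
\item $b\ge0$ and $\|b\|_{C^\theta(J')}\le\Lambda$.
\item There are a path $z$ with $[z]_{\alpha,I}\le\Lambda$ and matrix fields $a_s$ with $\|a_s\|_{C^1(D)}\le\Lambda$, satisfying \eqref{eq:nonlin} on $D$ with constant $\Lambda$, such that for $s\le t$
\[
\|\varphi_{s,t}-\id\|_{C^2(D)}\le\Lambda|t-s|^\alpha,\qquad\sup_D|X_{s,t}-x-a_sz_{s,t}|\le\Lambda|t-s|^{2\alpha}.
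\]
\item The function $g_t$ is smooth, transported and supported in $D$, with $0\le g_t\le1$ and $|\nabla^i_pg_t|\le\Lambda h^{-i}$ for $i=1,2$.
\end{enumerate}
Put $w=\int\chi g\,dv$ and $\Sigma=\{(t,p):t\in I,\ p\in\supp g_t\}$. Then, with $N=N(d,n,\theta,R,\Lambda)$,
\[
\int_{t_1+h}^{t_2}\|w(t)\|^2_{H^\gamma(\R^d)}\,dt\le Nh^{-1}\mathcal M,\qquad\mathcal M:=\int_\Sigma\chi+q(\Sigma).
\]
\end{lemma}

\begin{proof}
Let $\ell\le h^2$ be dyadic and let $\varrho$ be the Littlewood--Paley kernel at frequency $\ell^{-1}$. Since $\int_I\|w\|_{L_2}^2\lesssim\mathcal M$, it suffices to show
\begin{equation}\label{eq:LP}
\int_{t_1+h}^{t_2}\|\varrho*w(t)\|_{L_2}^2\,dt\lesssim\ell^{\theta^2/64}\mathcal M .
\end{equation}
Put $\eta=\theta/8$ and $\tau=\ell^{2-\eta}$, so that $\tau\le h$ and $\ell\le\tau^{1/2}\le\tau^\alpha\le\ell^{7/8}$. Extend $b$ from $J'$ by constants and mollify it at scale $\ell^{1/2}$, obtaining $\tilde b$. For $0\le r\le\tau$ let $\varrho_r(\cdot,v)=e^{r\tilde b(v)\Delta}\varrho$. Then $|b-\tilde b|\lesssim\ell^{\theta/2}$ and
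\begin{equation}\label{eq:kernel}
\|\nabla_x^i\D_v^j\varrho_r(\cdot,v)\|_{L_1}\lesssim\ell^{-i-5j/8}\quad(i+j\le2),\qquad\int|x||\varrho_r(x,v)|\,dx\lesssim\ell^{7/8}.
\end{equation}

\emph{Step 1.} Fix $y\in\R^d$ and $t-\tau<s<t$. We use \eqref{eq:kin} with
\[
\phi_r=g_r\,\varrho_{t-r}(y-X_{r,t},V_{r,t}),
\]
for which $\int\chi_t\phi_t=\varrho*w(t,y)$. The term $(\D_r\psi_r)\circ\varphi_r^{-1}$ equals $-\tilde b(V_{r,t})g_r(\Delta\varrho_{t-r})(y-X_{r,t},V_{r,t})$. By (b), (c) and \eqref{eq:kernel}, the function $\Delta\phi_r$ differs from $g_r(\Delta\varrho_{t-r})(y-X_{r,t},V_{r,t})$ by $O(\tau^\alpha\ell^{-2}+h^{-1}\ell^{-1})=O(\ell^{-3/2})$ in $L_1(dy)$. Hence, uniformly in $p$,
\[
\|(\D_r\psi_r)\circ\varphi_r^{-1}+b\Delta\phi_r\|_{L_1(dy)}\lesssim\ell^{-2+\theta/2},\qquad\|\D_v\phi_r\|_{L_1(dy)}\lesssim\ell^{-1}.
\]

Divide $\R^d$ into cubes $Q$ of side $\ell^{1/2}$. Let $Q^*$ be the concentric triple cube, and for the cubes meeting $(-R,R)^d$ pick $x_Q$ in the intersection. For $x\in Q$ we replace the kernel in $\phi_s$ by
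\[
I_{Q^*}(y)\,\varrho_{t-s}\big(y-x-a_s(x_Q,v)z_{s,t},v\big).
\]
In $L_1(dy)$, changing the first argument costs $O(\ell^{-1}(\tau^{2\alpha}+\ell^{1/2}\tau^\alpha))$, changing the second costs $O(\ell^{-5/8}\tau^\alpha)$, and the cut-off costs $O(\ell^{7/8-1/2})$. All three are $O(\ell^{1/4})$. Thus
\[
\varrho*w(t)=\sum_QI_{Q^*}W_Q(s,t)+\mathcal R(s,t),
\]
where, with $f_Q=\chi_sg_sI_Q$,
\[
W_Q(s,t,y)=\int f_Q(x,v)\,\varrho_{t-s}\big(y-x-a_s(x_Q,v)z_{s,t},v\big)\,dx\,dv,
\]
and
\begin{equation}\label{eq:rem}
\frac1\tau\int_{t_1+h}^{t_2}\int_{t-\tau}^t\|\mathcal R(s,t)\|_{L_1}\,ds\,dt\lesssim\big(\ell^{1/4}+\tau\ell^{-2+\theta/2}+\tau\ell^{-1}\big)\mathcal M\lesssim\ell^{\theta/4}\mathcal M .
\end{equation}

\emph{Step 2.} Fix $s$ and $Q$, and write $a(v)=a_s(x_Q,v)$. Let $t$ range over $(s,s+\tau)\cap I$. For $|\xi|\sim\ell^{-1}$, the integral $\int|\widehat{W_Q}(s,t,\xi)|^2dt$ is $|\hat\varrho(\xi)|^2$ times a quadratic form in $\widehat{f_Q}(\xi,\cdot)$, with kernel
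\[
\mathcal K(v,v')=\int e^{-i\xi\cdot(a(v)-a(v'))z_{s,t}}\,e^{-(t-s)(\tilde b(v)+\tilde b(v'))|\xi|^2}\,dt .
\]
Always $|\mathcal K|\le\tau$. Suppose that $|(a(v)-a(v'))^\top\xi|>\ell^{\eta/4}|\xi|$. The second factor is monotone in $t$, so integration by parts and \eqref{eq:irr} give
\[
|\mathcal K|\lesssim\tau^\alpha\ell^{2\alpha(1-\eta/4)}\le\tau\,\ell^{4\alpha-2+\eta/4}=\tau\,\ell^{\eta/8}.
\]
For each $v$, the remaining $v'$ form a set of measure $O(\ell^{\theta\eta/4})$, by \eqref{eq:nonlin}. Schur's test and Plancherel's theorem yield
\[
\int\|W_Q(s,t)\|_{L_2}^2\,dt\lesssim\tau\,\ell^{\theta\eta/8}\|f_Q\|_{L_2}^2 .
\]
The cubes $Q^*$ have bounded overlap and $|\varrho*w|\lesssim1$. Therefore $|\varrho*w|^2\lesssim\sum_Q|W_Q|^2+|\mathcal R|$. Averaging over $s$ and using \eqref{eq:rem}, we get \eqref{eq:LP}.
\end{proof}

\section{Continuity}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
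Fix $t_0\in\cT$ and $x_0\in\T^d$. We show that $u(t,x)$ has an essential limit as $t\uparrow t_0$ and $x\to x_0$. As $x_0$ is arbitrary, the limit is then a continuous function of $x_0$, and the convergence is uniform by compactness of $\T^d$.

\emph{Step 1: Blow-up.} With the scales of Lemma \ref{lem:path} (i), put $u^j(t,y)=u(t_0+\tau_jt,x_0+\rho_jy)$. With a rescaled measure $q^j$, it solves $\Pi(\varphi^j,j^{-2}\Phi')$ on $(-j,0)$, where $\varphi^j$ is the rescaled flow. By \eqref{eq:euler}, in $C^2_b$ and uniformly on bounded time intervals,
\[
\varphi^j_{s,t}(y,v)=\big(y+a(x_0+\rho_jy,v)z^j_{s,t},\,v\big)+\big(o(1)|t-s|^{2\alpha},\,o(1)|t-s|^\alpha\big)\qquad(j\to\infty).
\]
So, for $j\ge j(m)$, hypotheses (a) and (b) of Lemma \ref{lem:av} hold on $(-m-1,-m)$ with $J'=J$ and constants independent of $m$ and $j$. Write $a(v)=a(x_0,v)$ and $S_z(y,v)=(y+a(v)z,v)$. Then $\varphi^j_{0,t}\to S_{\zeta_t}$ in $C^2_{loc}$.

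Let $H$ be smooth and bounded, with $H=0$ on $(-\infty,0]$ and $H'>0$ on $(0,\infty)$. For $M\in\mathbb N$ put
\[
\psi_M(y,v)=H\big(v+M-\eps_0\sqrt{1+|y|^2}\big).
\]
The paths $z^j$ are uniformly bounded. Hence, for small $\eps_0$ and large $j$, the argument of $H$ composed with $\varphi^j_{t,0}$ has $v$-derivative at least $\frac12$. Testing with $\psi_M\circ\varphi^j_{t,0}$ gives
\begin{equation}\label{eq:qloc}
q^j\big([-m-1,-m)\times B_R\times\R\big)\le N_R\qquad(j\ge j(m)).
\end{equation}

Set $F^j_t=\chi^j_t\circ\varphi^j_{0,t}$. By \eqref{eq:kin}, \eqref{eq:qloc} and Helly's theorem, along a subsequence $F^j_t\to F_t$ weakly-$*$ in $L_\infty$ for almost all $t<0$, and $q^j\to\bar q$ vaguely. For $s<t$ outside a null set and all $\psi\in C_c^\infty(\R^{d+1})$,
\begin{equation}\label{eq:limit}
\int(F_t-F_s)\psi=-\int_{(s,t]\times\R^{d+1}}\D_v(\psi\circ S_{-\zeta_r})\,\bar q(dr,dp).
\end{equation}
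Moreover, $0\le F_t\le1$, and $F_t\circ S_{-\zeta_t}$ is non-increasing in $v$.

\emph{Step 2: The limit is independent of time.} Let $\Gamma$ be the range of $\zeta$. Call a bounded function $\psi\ge0$ \emph{$\Gamma$-monotone} if $\psi\circ S_{-z}$ is non-decreasing in $v$ for all $z\in\Gamma$. Equivalently, in the sense of distributions,
\begin{equation}\label{eq:mono}
\D_v\psi\ge(a'(v)z)\cdot\nabla_y\psi\qquad(z\in\Gamma).
\end{equation}
Products of $\Gamma$-monotone functions are $\Gamma$-monotone, and so are the functions $\psi_M$.

Suppose that $\psi$ is $\Gamma$-monotone and that $\supp\psi\cap\{v\le K+1\}$ is compact. Then $t\mapsto\int F_t\psi$ is non-increasing. To see this, mollify $\psi$ in $y$, which preserves \eqref{eq:mono}. Then mollify in $v$ at scale $\eps'$, which preserves it up to an error $O(\eps')$. Apply \eqref{eq:limit} and remove the mollifications in reverse order.

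Every $\psi\in C_c^\infty$ is a difference of two such functions, namely $N\psi_M+\psi$ and $N\psi_M$ with $M$ and $N$ large. Hence $F_t$ has a weak-$*$ limit $F$ as $t\to-\infty$. Since $\zeta$ is periodic, $F\circ S_{-z}$ is non-increasing in $v$ for every $z\in\Gamma$. That is, $1-F$ is $\Gamma$-monotone.

We claim that $F$ takes only the values $0$ and $1$. Apply Lemma \ref{lem:av} with $h=\frac12$ and a transported cut-off equal to one on $B_R\times[-K,K]$. On $B_R$, the function $w-u^j$ is then bounded in $C^1$. By \eqref{eq:qloc},
\[
\int_{-m-1/2}^{-m}\|u^j(t)\|^2_{H^\gamma(B_R)}\,dt\le N_R\qquad(j\ge j(m)).
\]
By Fatou's lemma there are non-exceptional times $s_m\in(-m-\frac12,-m)$ at which a subsequence of $u^j(s_m)$ is bounded in every $H^\gamma(B_R)$, with bounds independent of $m$. Thus $F_{s_m}=I_{v<U_m(y)}\circ S_{\zeta_{s_m}}$, where $(U_m)$ is relatively compact in $L_{1,loc}$. So a subsequence of $F_{s_m}$ converges strongly, and the claim follows.

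Now $(1-F)\psi_M$ is $\Gamma$-monotone, and therefore
\[
\int F_t(1-F)\psi_M\le\int F(1-F)\psi_M=0 .
\]
Letting $M\to\infty$ gives $F_t\le F$. The same argument for $-u$ gives $F_t\ge F$. Since $0\in\Gamma$, there is $U:\R^d\to[-K,K]$ with
\begin{equation}\label{eq:FU}
F_t=F=I_{v<U(y)}\qquad\text{for almost all }t<0 .
\end{equation}

\emph{Step 3: $U$ is continuous.} Inequality \eqref{eq:mono} is affine in $z$. For $\psi=1-F$ it therefore holds on the convex hull of $\Gamma$, which contains a ball $B_r$. Consequently, up to null sets,
\[
\{U>v\}+(a(v)-a(v'))z\subset\{U>v'\}\qquad(v>v',\ z\in B_r).
\]
Let $v>v'$ lie in $J$. By \eqref{eq:nonlin}, the function $a^\top\xi$ is not constant on $[v',v]$ for any $\xi\ne0$. So there is a partition $v=v_0>\dots>v_l=v'$ such that the columns of the matrices $a(v_{i-1})-a(v_i)$ span $\R^d$. Composing the inclusions, we get $\{U>v\}+e\subset\{U>v'\}$ for all small $e\in\R^d$. Applied to consecutive points of a fine grid in $J$, this gives $\|\delta_eU\|_{L_\infty}\to0$ as $e\to0$. Thus $U$ may be taken continuous.

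\emph{Step 4: De Giorgi iteration.} Let $\eps\in(0,1)$. Choose a smooth $P\ge U$ with $P(0)\le U(0)+\eps$ and $P=K+2$ outside $B_1$. Put $\Theta_t=(v-P(y))\circ\varphi^j_{t,0}$. There is $\delta\in(0,1)$ such that, for large $j$ and $t\in[-\delta,0]$, we have $\frac12\le\D_v\Theta_t\le2$, and $\{\Theta_t\ge0,\ v\le K+1\}$ lies in a fixed bounded set. In this step constants do not depend on $j$.

Let $h_i=\eps\delta2^{-i-3}$, $k_0=0$, $r_0=-\delta$, $k_{i+1}=k_i+4h_i$ and $r_{i+1}=r_i+2h_i$. Then $k_i\le\eps$ and $r_i\le-\delta/2$. Set
\[
Y_i=\int_{r_i}^0\int\chi^j_t\,I_{\Theta_t>k_i}\,dp\,dt .
\]
By \eqref{eq:FU}, $Y_0\to0$ as $j\to\infty$.

We test with $\vartheta(t)H_i(\Theta_t)$. Here $\vartheta$ increases from $0$ to $1$ within $(r_i,r_i+h_i)$, and $H_i$ is smooth and convex, vanishes below $k_i$, and has $H_i'=1$ above $k_i+h_i$. This gives
\begin{equation}\label{eq:cacc}
\esssup_{r_i+h_i<t<0}\int\chi^j_tI_{\Theta_t\ge k_i+2h_i}+q^j\big(r_i+h_i<t<0,\ \Theta_t\ge k_i+h_i\big)\lesssim h_i^{-2}Y_i .
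\end{equation}

Let $g_t$ be a smooth function of $\Theta_t$ which passes from $0$ to $1$ on $[k_i+2h_i,k_i+3h_i]$, multiplied by a transported cut-off which equals one for $v\le K$ and vanishes for $v\ge K+\frac34$. Let $w=\int\chi^jg\,dv$. By Lemma \ref{lem:av}, \eqref{eq:cacc} and the Gagliardo--Nirenberg inequality,
\[
\int_{r_{i+1}}^0\int w^{2+4\gamma/d}\lesssim\esssup_{r_{i+1}<t<0}\|w\|_{L_2}^{4\gamma/d}\int_{r_{i+1}}^0\|w\|^2_{H^\gamma}\le N^{i+1}Y_i^{1+2\gamma/d}.
\]
Wherever $\Theta_t(y,u^j(t,y))>k_{i+1}$ we have $w\ge h_i/2$. Hence $Y_{i+1}\le N^{i+1}Y_i^{1+2\gamma/d}$. If $j$ is large, it follows that $Y_i\to0$, that is, $\Theta_t(y,u^j(t,y))\le\eps$ almost everywhere on $(-\delta/2,0)\times\R^d$.

Fix one such $j$. As $t\uparrow0$ we have $\Theta_t\to v-P(y)$ uniformly. So the essential upper limit of $u(t,x)$ as $t\uparrow t_0$, $x\to x_0$ is at most $U(0)+2\eps$. In the same way, the essential lower limit is at least $U(0)-2\eps$. Letting $\eps\to0$ completes the proof.
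\end{proof}

\section{Distance to Lipschitz functions}

In this section and the next, Assumptions \ref{as:1} and \ref{as:2} hold, $u$ is a kinetic solution, and $t_0\in\cT$. Integrals in $x$ are over $\T^d$, except in the local coordinates of Step 1 below. For $L\ge1$ define
\[
\cE(t,L)=\inf\big\{\|u(t)-P\|_{L_2(\T^d)}^2:\ \Lip P\le L\big\}.
\]
The infimum may be taken over smooth $P$ with $|P|\le K$.

\begin{lemma}\label{lem:rel}
Let $s<t_0$ be non-exceptional, and suppose that $\varphi_{t,s}-\id$ and its Jacobian matrix are bounded by $1/(4L)$ for all $t\in[s,t_0]$. Then for every $E>\cE(s,L)$ there is a smooth, periodic, transported function $\Theta$ such that, on $(s,t_0)$,
\begin{gather}
\tfrac12\le\D_v\Theta\le\tfrac32,\qquad|\nabla_x\Theta|\le\tfrac32L,\qquad|\Theta|\le2K+2\ \text{ on }\T^d\times J,\label{eq:Th1}\\
\esssup_t\int(\chi_t-I_{\Theta_t<0})\,\Theta_t\,dp\le E,\qquad q((s,t_0))\le E.\label{eq:Th2}
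\end{gather}
Moreover, $\cE(t,3L)\le2\cE(s,L)$ for almost all $t\in(s,t_0)$.
\end{lemma}

\begin{proof}
Take a smooth $P$ with $|P|\le K$, $\Lip P\le L$ and $\|u(s)-P\|_{L_2}^2\le E$. The function $\Theta_t=(v-P(x))\circ\varphi_{t,s}$ satisfies \eqref{eq:Th1}. Test with $\Theta$ times a transported cut-off which equals one on a large range of $v$. The integral of this test function over $\{\Theta_t<0\}$ is constant in time, so
\[
\int(\chi_t-I_{\Theta_t<0})\Theta_t\,dp+\int_{(s,t]\times\T^d\times\R}\D_v\Theta\,dq=\tfrac12\|u(s)-P\|_{L_2}^2 .
\]
The first integrand is non-negative, and \eqref{eq:Th2} follows. The set $\{\Theta_t=0\}$ is the graph of a $3L$-Lipschitz function $P_t$, and the first integral is at least $\frac14\|u(t)-P_t\|^2_{L_2}$. This gives the last claim.
\end{proof}

\begin{lemma}\label{lem:lip}
Let $f:\T^d\to\R$ be bounded and measurable, and let $r,M>0$. Put
\[
A(c)=\frac1{|B_{rc}|}\int_{B_{rc}}\big|\{x\in\T^d:|\delta_ef(x)|>Mc\}\big|\,de .
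\]
Then there is $P$ with $\Lip P\le4M/r$ and $\|f-P\|_{L_2}^2\le N(d)M^2\sum_{c\in2^{\mathbb Z}}c^2A(c)$.
\end{lemma}

\begin{proof}
Call $x$ \emph{$c$-bad} if $|\delta_ef(x)|>Mc$ for more than a fraction $2^{-d-2}$ of the $e\in B_{rc}$. Let $c(x)$ be the largest $c\in2^{\mathbb Z}$ for which $x$ is $c$-bad, and zero if there is none. By Chebyshev's inequality, $\int c(x)^2dx\le2^{d+2}\sum_cc^2A(c)$.

For $x\ne y$, let $c$ be the least dyadic number with $c>c(x)\vee c(y)$ and $rc\ge|x-y|$. The balls of radius $rc$ about $x$ and $y$ share at least a fraction $2^{-d}$ of their volume. So they contain a common point at which $f$ is within $Mc$ of both $f(x)$ and $f(y)$. Hence
\[
|f(x)-f(y)|\le2Mc\le4M\big(c(x)+c(y)+|x-y|/r\big).
\]
The function $P(x)=\inf_y\big(f(y)+4Mc(y)+4M|x-y|/r\big)$ therefore satisfies $|f(x)-P(x)|\le4Mc(x)$.
\end{proof}

By Assumption \ref{as:2} there is $r_*\in(0,1)$ such that, at each point of $\T^d\times\bar J$, some $d$ columns of $\D_va$ form a matrix whose inverse has norm at most $1/(8r_*)$. Put $L_*=24n/r_*$. The next estimate is the main step.

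\begin{proposition}\label{prop:contr}
For every sufficiently small $\delta>0$, depending only on $\sigma$ and $K$, there is $N$ with the following property. For every sufficiently small $\kappa>0$ there is $\rho_\kappa>0$ such that, if $\rho\le\rho_\kappa$ is $\delta$-good and a smooth, periodic, transported $\Theta$ satisfies \eqref{eq:Th1} and \eqref{eq:Th2} on $(t_0-\rho^2,t_0)$ with $\frac32L\le1/\rho$, then
\[
\cE(t,L_*/\rho)\le N\kappa^{\gamma/2}E\qquad\text{for almost all }t\in(t_0-\rho^2/2,t_0).
\]
\end{proposition}

\begin{proof}
Let $I=(t_0-\rho^2,t_0)$ and $I'=(t_0-\frac34\rho^2,t_0)$. We take $\rho_\kappa$ so small that $N(\omega)\rho^{4\alpha}\le\delta\rho$ in \eqref{eq:euler}. Constants may depend on $\delta$, but not on $\rho$, $\kappa$, $E$ or the parameters $c,\lambda$ below. For $s,t\in\bar I$,
\begin{equation}\label{eq:flowrho}
\|\varphi_{s,t}-\id\|_{C^2_b}\lesssim\rho\,(|t-s|/\rho^2)^\alpha .
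\end{equation}
In particular, the maps $\varphi_{s,t}$ are uniformly bi-Lipschitz for the norm $|(x,v)|_\rho=\max(|x|_\infty/\rho,|v|)$. The functions $\Theta_t$ are uniformly Lipschitz for the same norm. Fix $c\in(0,\kappa]$ and put $\ell=c^{3/2}\rho$.

\emph{Step 1: Increments at the small scale $\ell$.} We show that for $|e|\le\ell$,
\begin{equation}\label{eq:small}
\frac1{\rho^2}\int_{I'}\int\big(|\delta_eu(s,x)|-c/2\big)_+\,dx\,ds\lesssim c^{\gamma/2-1}E .
\end{equation}
Let $p_s$ be a trajectory of the flow which stays in $\{|v|\le K+\frac12\}$ during $I$, and let $\mu>0$. Introduce the coordinates
\[
(x,v)=\iota_s(y,\tilde v):=p_s+(\mu\rho y,\mu\tilde v),\qquad s=t_0+\rho^2\tilde s .
\]
The transformed $\chi$ is again a kinetic function. It solves $\Pi(\tilde\varphi,0)$ on $(-1,0)$, where the flow is $\iota_t^{-1}\circ\varphi_{s,t}\circ\iota_s$ and the measure $\tilde q$ is the image of $\mu^{-d-2}\rho^{-d}q$.

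The new flow fixes the origin and is uniformly bi-Lipschitz. Write $D_R=(-R,R)^{d+1}$. For a suitable constant $R$, there is thus a transported cut-off $g$ which equals one on $D_1$ and is supported in $D_{R-2}$. By \eqref{eq:euler} and \eqref{eq:flowrho}, the hypotheses of Lemma \ref{lem:av} hold on $D_R$ with $h=\frac14$, $z=z^{\rho^2,\rho}$ and $a_s=\mu^{-1}(a\circ\iota_s-a(p_s))$, provided $\mu$ is below a fixed constant. Here \eqref{eq:nonlin} follows from Assumption \ref{as:2} and Taylor's formula.

For fixed $y$, the function $\delta_e\chi$ has one sign. So for $|e|\le1$, with $w$ as in Lemma \ref{lem:av},
\[
\int_{D_1}|\delta_e\chi|\le\|\delta_ew\|_{L_1}+N|e|\int_{D_R}\chi,\qquad\|\delta_ew\|_{L_1}\lesssim|e|^\gamma\|w\|_{H^\gamma}|\{w\ne0\}|^{1/2}.
\]
Since $\chi$ is non-increasing in its last variable, $|\{w\neq0\}|\le\int_{D_R}\chi$. Lemma \ref{lem:av} now gives, in the original variables and for $|e|\le\mu\rho$,
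\begin{equation}\label{eq:cell}
\frac1{\rho^2}\int_{I'}\int_{\iota_sD_1}|\delta_e\chi|\lesssim\Big(\frac{|e|}{\mu\rho}\Big)^\gamma\Big(\frac1{\rho^2}\int_I\int_{\iota_sD_R}\chi+\frac1\mu\,q\big(s\in I,\ p\in\iota_sD_R\big)\Big).
\end{equation}

Let $c/8\le\lambda\le2K+2$ and $\mu=\lambda/N_1$, with $N_1$ a large constant. For small $\kappa$ we have $\ell\le\mu\rho$. At one time in $I$, choose a maximal subset of $\{\lambda\le\Theta\le2\lambda,\ |v|\le K+\frac14\}$ whose points are separated by a small fixed multiple of $\mu$ in $|\cdot|_\rho$. Move these points with the flow. At each $s\in I$, the corresponding boxes $\iota_sD_1$ cover $\{\lambda\le\Theta_s\le2\lambda,\ |v|\le K\}$. The boxes $\iota_sD_R$ have bounded overlap and lie in $\{\Theta_s\ge\lambda/2\}$. Summing \eqref{eq:cell} and using \eqref{eq:Th2}, we find
\[
\frac1{\rho^2}\int_{I'}\int_{\lambda\le\Theta_s\le2\lambda}|\delta_e\chi|\lesssim\Big(\frac{c^{3/2}}\lambda\Big)^\gamma\frac E\lambda\qquad(|e|\le\ell).
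\]
The same bound holds on $\{\lambda\le-\Theta_s\le2\lambda\}$, by considering $1-\chi$. Sum over $\lambda=2^ic/8$, $i\ge0$. For each $x$, the set $\{v:|\Theta_s|<c/8\}$ has length at most $c/2$, and $\int|\delta_e\chi|\,dv=|\delta_eu|$. This proves \eqref{eq:small}.

\emph{Step 2: Approximate Galilean invariance.} Let $e\in\R^d$ and $c'\in\R$ be independent auxiliary random variables, with probability $\mathbf P$ and expectation $\mathbf E$. We give $e/\ell$ a fixed smooth density supported in $B_1$. We give $c'/c$ a fixed smooth density supported in $[\frac12,2]$ and positive on $[\frac34,\frac54]$. Let $\Psi$ be the density of $(e,-c')$, so that $\|\nabla\Psi\|_{L_1}\lesssim\ell^{-1}$. For $s\le t$ in $I$, set
\[
\mathcal H_t=\{v<u(t,x)\},\qquad\mathsf T_{s,t}(p)=\varphi_{s,t}\big(\varphi_{t,s}(p)+(e,-c')\big),\qquad\mathcal Q_s(t)=\mathbf E\,|\mathcal H_t\setminus\mathsf T_{s,t}^{-1}\mathcal H_t| .
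\]
We claim that
\begin{equation}\label{eq:doubling}
\mathcal Q_s(t)\le\mathcal Q_s(s)+Nc^{-1/2}E .
\end{equation}
Put $\phi_{r,r'}(p,p')=\Psi(\varphi_{r',s}(p')-\varphi_{r,s}(p))$. Then $\mathcal Q_s(t)=\iint\chi_t(p)(1-\chi_t(p'))\phi_{t,t}$. On the support of $\phi_{r,r}$ we have $|p-p'|\lesssim c$. So \eqref{eq:flowrho} gives
\[
|(\D_v+\D_{v'})\phi_{r,r'}|\lesssim(\rho c+o(1))\,|\nabla\Psi|\big(\varphi_{r',s}(p')-\varphi_{r,s}(p)\big)\qquad\text{as }|r-r'|\to0 .
\]

Partition $[s,t]$ by non-exceptional times. On each subinterval, use \eqref{eq:kin} to advance first the time of $1-\chi(p')$ and then the time of $\chi(p)$. The increments are integrals with respect to $q$ of
\[
\int\chi_r(p)\,\D_{v'}\phi_{r,r'}\,dp\qquad\text{and}\qquad-\int(1-\chi_{r'}(p'))\,\D_v\phi_{r,r'}\,dp',
\]
respectively. Since $\phi\ge0$ and $\chi$ is non-increasing in $v$, we have $\int\chi\,\D_v\phi\,dp\ge0$ and $\int(1-\chi)\D_{v'}\phi\,dp'\le0$. Hence each of the two expressions is at most the integral of $|(\D_v+\D_{v'})\phi_{r,r'}|$, which is $O((\rho c+o(1))/\ell)$. Refining the partition and using \eqref{eq:Th2} gives \eqref{eq:doubling}.

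Now $\mathcal Q_s(s)=\mathbf E\int(-\delta_eu(s,x)-c')_+dx$. Fix a non-exceptional $t\in(t_0-\rho^2/2,t_0)$. By \eqref{eq:small}, \eqref{eq:doubling} and the choice of $\zeta^*$, there are $2n$ times $s_{k,\pm}\in I'$, preceding $t$, such that
\begin{equation}\label{eq:times}
|\beta_{s_{k,\pm},t}\pm\rho\,\mathsf e_k|\le2\delta\rho,\qquad\mathcal Q_{s_{k,\pm}}(t)\lesssim c^{\gamma/2-1}E .
\end{equation}

\emph{Step 3: Increments at the scale $c\rho$.} Let $\mathsf T$ be the composition of the $2n$ maps $\mathsf T_{s_{k,\pm},t}$, formed with independent copies $(e_{k,\pm},c'_{k,\pm})$ of $(e,c')$. Each factor preserves volume, so
\begin{equation}\label{eq:comp}
\mathbf E\,|\mathcal H_t\setminus\mathsf T^{-1}\mathcal H_t|\lesssim c^{\gamma/2-1}E .
\end{equation}
Fix $p=(x,v)$ with $|v|\le K+\kappa$, and write $\mathsf T(p)=(x+c\rho Z,\,v-Z')$. By \eqref{eq:euler} and \eqref{eq:times}, we have $|Z'|\le5nc$ and
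\[
Z=\sum_k\frac{c'_{k,+}-c'_{k,-}}c\,\D_va(p)\,\mathsf e_k+O(\delta+\kappa^{1/2}+\rho).
\]
Here the implied constant depends only on $\sigma$, since $|\beta_{s,t}|\le4\rho$ on $I$. Furthermore, $Z$ is a uniformly Lipschitz function of the variables $c'_{k,\pm}/c$.

Choose $d$ columns of $\D_va(p)$ forming a matrix $\mathsf M$ with $|\mathsf M^{-1}|\le1/(8r_*)$. Let $y\in\R^d$ collect the corresponding variables $c'_{k,+}/c-1$. With probability bounded below, all the other variables $c'_{k,\pm}/c$ are within $\delta$ of one. Condition on such values and on all the $e_{k,\pm}$. If $\delta,\kappa,\rho$ are small, then $|Z(y)-\mathsf My|\le r_*$ on $\bar B_{1/4}$.

For $\bar z\in B_{r_*}$, the map $y\mapsto y+\mathsf M^{-1}(\bar z-Z(y))$ sends $\bar B_{1/4}$ into itself. By Brouwer's theorem, $Z(\bar B_{1/4})\supset B_{r_*}$. As $Z$ is Lipschitz, it follows that
\[
\mathbf P(Z\in\mathcal A)\gtrsim|\mathcal A|\qquad\text{for every Borel set }\mathcal A\subset B_{r_*}.
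\]

Suppose that $u(t,x)-c<v<u(t,x)$ and $u(t,x+c\rho Z)<u(t,x)-6nc$. Then $p\in\mathcal H_t$ and $\mathsf T(p)\notin\mathcal H_t$. Let $A(c)$ be as in Lemma \ref{lem:lip}, with $f=u(t)$, $r=r_*\rho$ and $M=6n$. From \eqref{eq:comp} and the symmetry $e\mapsto-e$ we obtain $cA(c)\lesssim c^{\gamma/2-1}E$, that is,
\[
c^2A(c)\lesssim c^{\gamma/2}E\qquad(0<c\le\kappa).
\]
By Theorem \ref{thm:cont}, if $\rho_\kappa$ is small then $\|\delta_eu(t)\|_{L_\infty}\le\kappa$ for $|e|\le K\rho$. Together with $|u|\le K$, this shows that $A(c)=0$ for all $c>\kappa$. Lemma \ref{lem:lip} finishes the proof.
\end{proof}

\section{Proof of the H\"older regularity}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
If $\rho$ is $\delta$-good, then $|\beta_{s,t}|\le2\delta\rho$ for $s,t\in[t_0-\rho^2/2,t_0]$. In view of \eqref{eq:euler}, we can fix $\delta$ so small that Proposition \ref{prop:contr} holds and that, for all small $\delta$-good $\rho$, Lemma \ref{lem:rel} applies with $L=L_*/\rho$ and $s>t_0-\rho^2/2$.

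By Lemma \ref{lem:path} (ii) there are small $\delta$-good numbers $\rho_1,\rho_2,\dots$ and a constant $N_2$ with
\[
\rho_{i+1}\le\rho_i/(2L_*),\qquad\rho_i\ge N_2^{-i}.
\]
Choose $t_i\in(t_0-\rho_i^2/2,\,t_0-\rho_i^2/4)$ successively, avoiding the exceptional null sets. Put $E_i=\cE(t_i,L_*/\rho_i)$.

For any $E>E_i$, Lemma \ref{lem:rel} with $s=t_i$ provides a function $\Theta$ which satisfies the hypotheses of Proposition \ref{prop:contr} with $\rho=\rho_{i+1}$. So for every small rational $\kappa$ we have $E_{i+1}\le N\kappa^{\gamma/2}E_i$ for all large $i$, with $N$ independent of $\kappa$. Hence $E_i=O(\eps^i)$ for every $\eps>0$.

By Lemma \ref{lem:rel}, $q((t_i,t_0))\le E_i$, and therefore $q((t_0-r,t_0))=O(r^M)$ for all $M$. Since this holds for almost all $t_0$, the time marginal of $q$ is singular.

Let $f=u(t_0-)$. By Lemma \ref{lem:rel} and Theorem \ref{thm:cont}, the squared $L_2$-distance from $f$ to the $3L_*N_2^i$-Lipschitz functions is at most $2E_i$. Thus, for all $M$ and all $L\ge1$, there is $P$ with $|P|\le K$, $\Lip P\le L$ and $\|f-P\|_{L_2}^2\le N_ML^{-M}$. For $\nu\in[2,\infty)$ this gives
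\[
\|\delta_ef\|_{L_\nu}\le L|e|+2\|f-P\|_{L_\nu}\le L|e|+4K\big(N_ML^{-M}\big)^{1/\nu}.
\]
Taking $L=|e|^{-\eps}$ and $M=\nu/\eps$, we get $\|\delta_ef\|_{L_\nu}\lesssim|e|^{1-\eps}$ for $|e|\le1$. Hence $f\in B^{1-\eps}_{\nu,\infty}(\T^d)\subset C^{1-\eps-d/\nu}(\T^d)$ for all small $\eps$ and large $\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{LPS13,GS17a}, $u$ is a kinetic solution and belongs to $C([0,T];L_1(\T^d))$, and the solution map is an $L_1$-contraction which commutes with translations. Given $s>0$, pick $t_0\in\cT\cap(0,s)$. By Theorem \ref{thm:holder},
\[
\|\delta_eu(t)\|_{L_1}\le\|\delta_eu(t_0)\|_{L_1}\le N_\lambda|e|^\lambda
\]
for all $t\ge t_0$ and $\lambda<1$, which implies the claim.
\end{proof}

\appendix
\section{}

\begin{proposition}\label{prop:app}
Let $\sigma$ and $G$ be as in Assumption \ref{as:1}, and let the hypotheses of the existence theorem of \cite{DG20} hold with a bounded initial condition. Let $u$ be the entropy solution. Then $u$ is a kinetic solution for almost every $\omega$ such that $|u(\omega)|\le K$.
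\end{proposition}

\begin{proof}
By \cite[Sections 5 and 6]{DG20}, $u$ is the almost everywhere limit of $W^1_2$-valued solutions $u_l$ of \eqref{eq:main} with non-degenerate nonlinearities $\Phi_l$. Moreover, $\Phi_l'\to\Phi'$ locally uniformly, and the measures $q_l=\delta_0(v-u_l)\Phi_l'(u_l)|\nabla u_l|^2$ have bounded expected mass, where $\delta_0$ is the Dirac mass.

Let $\chi^l$ be the kinetic function of $u_l$, and view $\sV_k$ as a first order operator. For a test function $\phi$, It\^o's formula for $\int\int_{-\infty}^{u_l}\phi\,dv\,dx$ reads
\[
d\langle\chi^l,\phi\rangle=\big\langle\chi^l,\Phi_l'\Delta\phi+\sV_0\phi+\tfrac12\sV_k\sV_k\phi\big\rangle\,dt+\langle\chi^l,\sV_k\phi\rangle\,d\beta^k-\langle q_l(dt),\D_v\phi\rangle .
\]
The function $\phi_t=\psi_t\circ\varphi_t^{-1}$ satisfies
\[
d\phi=\big((\D_t\psi)\circ\varphi_t^{-1}-\sV_0\phi+\tfrac12\sV_k\sV_k\phi\big)\,dt-\sV_k\phi\,d\beta^k .
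\]
In It\^o's product rule all terms containing the vector fields cancel. This gives \eqref{eq:kin} for $(u_l,q_l,\Phi_l')$. It holds almost surely for a countable dense set of $\psi$, hence for all $\psi$.

By Fatou's lemma, for almost every $\omega$ a subsequence of $q_l$ has bounded mass and converges vaguely to a finite measure $q$. We pass to the limit in \eqref{eq:kin} at those times at which $u_l(t)\to u(t)$ almost everywhere and which are not charged by $q$.

Finally, suppose that $|u|\le K$. Then \eqref{eq:kin} gives $\int\D_v\phi\,dq=0$ for admissible $\phi$ supported in $\{|v|>K\}$. By a partition of unity in time, this extends to all smooth $\phi$ with such support. So $\D_vq=0$ on $\{|v|>K\}$, and since $q$ is finite it vanishes there.
\end{proof}

\end{document}
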